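\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks

\begin{document}

\title{The dimension of the singular set for minimizers of quasiconvex
functionals with constant or variable exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Minimizers of strongly quasiconvex functionals
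\[
 \F(u)=\int F(x,u,Du)\,dx,\qquad F(x,u,Du)\approx(1+|Du|^2)^{p(x)/2},
\]
are regular outside a closed set of measure zero. For constant $p$, Kristensen
and Mingione proved that this set has Hausdorff dimension less than $n$ if the
minimizer is Lipschitz continuous. Under the natural growth condition on
$D_z^2F$ we remove the Lipschitz assumption, and we show that $Du$ is
fractionally differentiable. If $D_z^2F$ is uniformly continuous in a scale
invariant sense, we obtain a dimension estimate for merely continuous
coefficients. For convex integrands this estimate is $n-\min\{2,\inf p\}$.
\end{abstract}

\section{Introduction and main theorems}

This paper estimates the size of the singular set of minimizers of
\[
 \F(u,D):=\int_D F(x,u,Du)\,dx,\qquad
 u:\Omega\subset\R^n\to\R^N,\quad n\ge2,\ N\ge1,
\]
where $F$ is quasiconvex in the gradient variable and grows like $|Du|^{p(x)}$.
A constant exponent is allowed, and it is the principal case.

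Vector valued minimizers can be singular even when $F=F(Du)$ is smooth and
uniformly convex \cite{SY}. Evans \cite{E} proved that minimizers of strongly
quasiconvex integrals are of class $C^{1,\beta}$ outside a closed set of
Lebesgue measure zero. His theorem was extended to integrands depending on
$(x,u)$ in \cite{GM,AF1}, to subquadratic growth in \cite{CFM}, and to variable
exponents in \cite{AM}. For coefficients that are only continuous, Foss and
Mingione \cite{FM} proved the H\"older continuity of $u$ outside a closed null
set.

For convex problems more is known about the singular set, because one can take
difference quotients. Its Hausdorff dimension is at most $n-2$ in the
autonomous case \cite{G}. Mingione \cite{M1} obtained the bound $n-2\alpha$ for
elliptic systems that are $C^{0,\alpha}$ in $x$, and Kristensen and Mingione
\cite{KM1} obtained bounds below $n$ for convex integrands that are H\"older
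continuous in $(x,u)$. These bounds tend to $n$ as the H\"older exponent tends
to zero.

Quasiconvexity gives no control of difference quotients, and whether the
singular set has dimension less than $n$ is a long-standing question; see
\cite{M2,KM2}. The closest result that we know is due to Kristensen and
Mingione \cite{KM2}. They showed that the singular set of a \emph{Lipschitz}
minimizer is uniformly porous, and hence has dimension less than $n$. Minimizers
need not be Lipschitz, by \cite{SY}. Here we answer the question without any a
priori assumption on the minimizer. We also treat the continuous coefficients of
\cite{FM}, for which we know of no dimension estimate even for general convex
integrands.

\medskip
Let $\Omega$ be a bounded open set, let $1<p_-\le p_+<\infty$ and $L\ge1$, and
write $\jp z:=(1+|z|^2)^{1/2}$. Let $\omega_0,\omega_1$ be continuous, concave,
nondecreasing functions on $[0,\infty)$ which vanish at $0$, with
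$\omega_0\le1$. The exponent $p:\Omega\to[p_-,p_+]$ is assumed to satisfy
\begin{equation}\label{p}
 |p(x)-p(y)|\le\omega_1(|x-y|),\qquad
 \lim_{r\to0}\omega_1(r)\log\frac1r=0 .
\end{equation}
For constant $p$ one can take $\omega_1\equiv0$. The integrand
$F:\Omega\times\R^N\times\R^{N\times n}\to\R$ is $C^2$ in its last variable, and
satisfies the following conditions for all values of the arguments.
\begin{itemize}
\item[(F1)] $L^{-1}\jp z^{p(x)}\le F(x,v,z)\le L\jp z^{p(x)}$ and
$|D_z^2F(x,v,z)|\le L\jp z^{p(x)-2}$.
\item[(F2)] For every $\phi\in C_c^\infty(\R^n;\R^N)$,
\[
 \int\big[F(x,v,z+D\phi(y))-F(x,v,z)\big]dy
 \ge\frac1L\int(\jp z+|D\phi|)^{p(x)-2}|D\phi|^2dy .
\]
\item[(F3)] $|F(x,v,z)-F(y,w,z)|$ is at most
\[
 L\big[\omega_0(|x-y|+|v-w|)+\omega_1(|x-y|)\log(e\jp z)\big]
 \jp z^{\max\{p(x),p(y)\}} .
\]
\item[(F4)] For each $M<\infty$ there is a nondecreasing function $\mu_M$ with
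$\mu_M(0+)=0$ such that, if $\jp z\le M$ and $|\xi|\le\jp z/2$, then
\[
 |D_z^2F(x,v,z+\xi)-D_z^2F(x,v,z)|\le\mu_M(|\xi|/\jp z)\jp z^{p(x)-2}.
\]
\end{itemize}
Condition (F2) is strong quasiconvexity. Conditions (F3) and (F4) are automatic
when $F=F(z)$ and $p$ is constant. We say that (F4) holds \emph{uniformly} if
$\mu_M$ can be chosen independent of $M$; a condition of this type is used in
\cite{FM}. We say that the \emph{coefficients are H\"older continuous} if, for
some $\alpha\in(0,1]$,
\begin{equation}\label{H}
 \sup_{t>0}\,t^{-\alpha}\big(\omega_0(t)+\omega_1(t)\big)<\infty .
\end{equation}

\begin{defi}
A map $u\in W^{1,1}_\loc(\Omega;\R^N)$ is a local minimizer of $\F$ if
$|Du|^{p(x)}\in L^1_\loc(\Omega)$ and
$\F(u,\supp\phi)\le\F(u+\phi,\supp\phi)$ for all
$\phi\in W^{1,1}(\Omega;\R^N)$ with compact support in $\Omega$.

We denote by $\Sigma_1$ the set of points of $\Omega$ having no neighbourhood in
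which $Du$ is H\"older continuous. We denote by $\Sigma_0$ the set of points
having no neighbourhood in which $u$ is of class $C^{0,\gamma}$ for every
$\gamma<1$. Both sets are relatively closed.
\end{defi}

In the three theorems below, \eqref{p} and (F1)--(F4) are in force and $u$ is a
local minimizer of $\F$. By the \emph{data} we mean $n,N,p_-,p_+,L$. We write
$V_q(z):=\jp z^{(q-2)/2}z$.

\begin{thm}\label{T1}
Assume \eqref{H}. There is $s>0$, depending only on the data and $\alpha$, such
that $Du\in W^{s,1}_\loc(\Omega)$ and
\[
 \dim_{\mathcal H}\Sigma_1\le n-s .
\]
If $p$ is constant, then also $V_p(Du)\in W^{s,2}_\loc(\Omega)$.
\end{thm}

\begin{thm}\label{T2}
Assume that \textup{(F4)} holds uniformly. There is $\delta>0$, depending only
on the data, such that for every compact set $K\subset\Sigma_0$
\[
 \sup_{0<r<1}\,r^{-\delta}\,\big|\{x\in\R^n:\dist(x,K)<r\}\big|<\infty .
\]
In particular $\dim_{\mathcal H}\Sigma_0\le n-\delta$. If \eqref{H} holds, the
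same is true for $\Sigma_1$, with the same $\delta$.
\end{thm}

\begin{thm}\label{T3}
Assume that \textup{(F4)} holds uniformly and that
\begin{equation}\label{convex}
 D_z^2F(x,v,z)\xi\cdot\xi\ge L^{-1}\jp z^{p(x)-2}|\xi|^2
 \qquad\text{for all }x,v,z,\xi .
\end{equation}
Then $\dim_{\mathcal H}\Sigma_0\le n-\min\{2,p_-\}$. If \eqref{H} holds, the
same is true for $\Sigma_1$.
\end{thm}

\begin{rem}\rm
The bounds in Theorems \ref{T2} and \ref{T3} do not depend on the modulus of
continuity of the coefficients. For $p_-\ge2$, Theorem \ref{T3} gives the bound
$n-2$ of the autonomous case. An example for Theorem \ref{T2} is
$c(x,v)\jp z^{p(x)}+(\det z)^2$, where $N=n$, $p_-\ge2n$, and $c$ is uniformly
continuous and lies between two positive constants.

We use both the upper bound on $D_z^2F$ in (F1) and the weight $\jp z$ in (F2).
Partial regularity is known without them \cite{AF1}, but we make no claim about
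the dimension in that generality. We do not prove porosity, and the exponents
$s$ and $\delta$ are not claimed to be optimal.
\end{rem}

The proofs start from the freezing argument of Ragusa and Tachikawa \cite{RT},
which develops that of Coscia and Mingione \cite{CM}. One freezes the exponent
on a small cube and uses the higher integrability of $Du$ to pay for the error.
In \cite{RT} the frozen functional has regular minimizers, and their regularity
passes to $u$ at every point. Our frozen functional may have singular minimizers,
so we transfer an integral estimate instead. This is a Caccioppoli inequality in
general, and an estimate of second derivatives in the convex case.

The new step is to integrate the excess over all cubes of a given size that meet
a given compact set. We measure the excess by the gap in Jensen's inequality,
which splits exactly when a cube is subdivided. This allows hole filling in the
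sense of Widman \cite{W} \emph{between scales}, and the integrated excess decays
like a power of the size. Near the singular set the excess is comparable to the
energy, so it absorbs the freezing error, however slowly that error tends to
zero. The idea of summing the excess over scales is due to \cite{KM2}, where it
rests on a theorem of Dorronsoro \cite{Do}.

\section{Preliminary results}

The letter $C$ stands for constants that depend only on the data, and
$A\approx B$ means $C^{-1}A\le B\le CA$. Constants $C_*$ may also depend on $u$,
on the moduli, and on sets and parameters that have been fixed, but never on the
cube under consideration. We write $Q_r(x)$ for the open cube with centre $x$
and side $r$, $tQ$ for the concentric dilate of $Q$, and $(g)_Q=\fint_Qg$. The
arithmetic mean over a finite family is denoted by $\avg$.

Put $p_*=\min\{2,p_-\}$ and $p^*=\max\{2,p_+\}$. For $q\in[p_-,p_+]$ and $a\ge1$
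let
\[
 \psi_{q,a}(t):=(a+t)^{q-2}t^2=a^q\psi_{q,1}(t/a),\qquad t\ge0 .
\]
This function is convex, and $p_*\psi_{q,a}\le t\psi_{q,a}'\le p^*\psi_{q,a}$.
Also $\psi_{q,a}\approx\psi_{q,a'}$ if $a/2\le a'\le2a$. We recall the
elementary estimates (see \cite{AF2,DE})
\begin{equation}\label{int}
 \int_0^1\jp{z+t\xi}^{q-2}dt\approx\int_0^1(1-t)\jp{z+t\xi}^{q-2}dt
 \approx(\jp z+|\xi|)^{q-2}
\end{equation}
and
\begin{equation}\label{B}
\begin{split}
 B_q(z,\xi)&:=\jp{z+\xi}^q-\jp z^q-q\jp z^{q-2}z\cdot\xi\\
 &\approx\psi_{q,\jp z}(|\xi|)\approx|V_q(z+\xi)-V_q(z)|^2 .
\end{split}
\end{equation}

We begin with a Poincar\'e inequality in which the small scale oscillations of
the gradient carry a small constant.

\begin{lem}\label{poinc}
Let $\psi:[0,\infty)\to[0,\infty)$ be convex, with $\psi(0)=0$ and
$\psi(2t)\le2^{p^*}\psi(t)$. Let $Q$ be a cube of side $r$, and let $\D$ be its
partition into $m^n$ congruent cubes. For $v\in W^{1,1}(Q;\R^N)$,
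\[
 \fint_Q\psi\Big(\frac{|v-(v)_Q|}r\Big)dx
 \le\frac Cm\fint_Q\psi(|Dv|)\,dx+C\avg_{P\in\D}\psi(|(Dv)_P|),
\]
where $C$ does not depend on $m$.
\end{lem}

\begin{proof}
We may take $Q=(0,1)^n$. Given $x,y\in Q$, let
$x^i=(y_1,\dots,y_i,x_{i+1},\dots,x_n)$, and let $\Gamma_i$ be the unit segment
in $Q$ parallel to $e_i$ that contains $x^{i-1}$ and $x^i$. If $(x,y)$ is
uniformly distributed in $Q\times Q$, then $x^i$ is uniformly distributed in
$Q$, and so is a uniformly chosen point of $\Gamma_i$. Since
$|v(x)-v(y)|\le\sum_i\int_{\Gamma_i}|Dv|$ for a.e.\ $(x,y)$, Jensen's inequality
gives $\int_Q\psi(|v-(v)_Q|)\le C\int_Q\psi(|Dv|)$.

Let $\pi g$ be the step function equal to $(g)_P$ on each $P\in\D$. The last
inequality, rescaled to each $P$, gives
\begin{equation}\label{po1}
 \int_Q\psi(|v-\pi v|)\,dx\le C\int_Q\psi(|Dv|/m)\,dx
 \le\frac Cm\int_Q\psi(|Dv|)\,dx .
\end{equation}
The means of $v$ over the two faces of $P$ orthogonal to $e_i$ differ by exactly
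$(D_iv)_P/m$. Each of them differs from $(v)_P$ by at most $(|Dv|)_P/m$. Adding
along the row of cubes that contains $\Gamma_i$, we find
\[
 |\pi v(x^i)-\pi v(x^{i-1})|
 \le\frac{(\pi|Dv|)(x^{i-1})+(\pi|Dv|)(x^i)}m+\int_{\Gamma_i}|\pi Dv| .
\]
We sum over $i$, apply $\psi$, and integrate in $(x,y)$. By Jensen's inequality,
\[
 \int_Q\psi(|\pi v-(v)_Q|)\,dx
 \le\frac Cm\int_Q\psi(|Dv|)\,dx+C\int_Q\psi(|\pi Dv|)\,dx .
\]
Together with \eqref{po1}, this proves the lemma.
\end{proof}

From now on $u$ is a local minimizer, $H:=\jp{Du}^{p(x)}$, and
$\Omega'\Subset\Omega$ is a fixed open set. Let
\[
 \omega_2(r):=\sup_{0<\rho\le r}\omega_1(\rho)\log(1/\rho),
\]
which tends to zero with $r$. We choose $r_0<1/e$ so small that
$\int_{\Omega'}H\le1/r_0$ and $\sqrt n\,\omega_2(r_0)\le1/(4n)$. We shall
decrease $r_0$ when necessary. A cube $Q=Q_r(x_0)$ is \emph{admissible} if
$Q\subset\Omega'$ and $r\le r_0$. For such a cube we use the notation
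\[
 Q'=\tfrac12Q,\qquad q=p(x_0),\qquad d=\osc_Qp,\qquad
 \lambda=\lambda(Q)=\fint_Q\jp{Du}\,dx .
\]
Since $d\le\sqrt n\,\omega_1(r)$, we have $d\le1/(4n)$ and
\begin{equation}\label{log}
 1\le\lambda\le\fint_QH\,dx\le r^{-n-1},\qquad
 \lambda^d\le\Big(\fint_QH\,dx\Big)^d\le C .
\end{equation}

The next result goes back to Zhikov \cite{Z}. We follow the argument in
\cite{RT}, in order to see that the constants depend only on the data.

\begin{prop}\label{high}
There is $\sigma\in(0,1/2]$, depending only on the data, such that
$H\in L^{1+2\sigma}_\loc(\Omega)$. If $r_0$ is small enough, every admissible
cube satisfies $d\le\sigma/4$ and
\begin{equation}\label{RH}
 \fint_{Q'}\jp{Du}^{q+\sigma}dx\le C\lambda^{q+\sigma}.
\end{equation}
\end{prop}

\begin{proof}
Let $p_1=\inf_Qp$ and $p_2=\sup_Qp$. For $r/2\le\rho_1<\rho_2\le r$ let $\eta$ be
a cut-off function equal to $1$ on $Q_{\rho_1}(x_0)$ and to $0$ outside
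$Q_{\rho_2}(x_0)$, with $|D\eta|\le C/(\rho_2-\rho_1)$. Comparing $u$ with
$u-\eta(u-(u)_Q)$ and using (F1), we get
\[
 \int_{Q_{\rho_1}}H\le C\int_{Q_{\rho_2}\setminus Q_{\rho_1}}H
 +C\Big(\frac r{\rho_2-\rho_1}\Big)^{p_+}
 \int_Q\Big(1+\frac{|u-(u)_Q|}r\Big)^{p_2}.
\]
Fix $\nu<1$ with $\nu p_-\ge1$ and $1/\nu\le1+1/(4n)$. Then
$1/(\nu p_1)-1/p_2\le1/(2n)$. Hole filling, the iteration lemma
\cite[Lemma 6.1]{G}, the Sobolev--Poincar\'e inequality and \eqref{log} give
\[
 \fint_{Q'}H\le C\Big(\fint_Q\jp{Du}^{\nu p_1}\Big)^{\frac{p_2}{\nu p_1}}
 \le C\Big(\fint_QH^\nu\Big)^{\frac{p_2}{\nu p_1}}
 \le C\Big(\fint_QH^\nu\Big)^{\frac1\nu}.
\]
This holds in every admissible cube. By Gehring's lemma, and since the exponent
on the right of such an inequality can be lowered at will \cite[Chapter 6]{G},
there is $\sigma$ such that
\[
 \Big(\fint_{Q'}H^{1+2\sigma}\Big)^{\frac1{1+2\sigma}}
 \le C\Big(\fint_QH^{1/p_+}\Big)^{p_+}\le C\lambda^{p_2}\le C\lambda^{p_1}.
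\]
Decrease $r_0$ so that $d\le\sigma/4$. Then $q+\sigma\le p_1(1+2\sigma)$, and
\eqref{RH} follows from H\"older's inequality.
\end{proof}

In particular $\lambda^{q+\sigma}\le\fint_QH^{1+2\sigma}$. By Fubini's theorem,
\begin{equation}\label{fub}
 \int_{\{x\,:\,Q_r(x)\subset\Omega'\}}\lambda(Q_r(x))^{p(x)+\sigma}dx\le C_*
 \qquad\text{for }r\le r_0 .
\end{equation}

For an admissible cube $P$ with centre $x_P$, and for $q\in p(\Omega)$ such that
$Du\in L^q(P)$, we define the \emph{excess}
\[
 E_q(P):=\fint_P\jp{Du}^qdx-\jp{(Du)_P}^q\ge0,\qquad E(P):=E_{p(x_P)}(P).
\]
For every $z\in\R^{N\times n}$ we have the identity
\begin{equation}\label{id}
 \fint_PB_q(z,Du-z)\,dx=E_q(P)+B_q(z,(Du)_P-z).
\end{equation}
The integrand frozen on an admissible cube $Q=Q_r(x_0)$ is
\[
 F_0(z):=F(x_0,(u)_{Q'},z).
\]
The relative error of freezing will be measured by
\[
 \kappa=\kappa(Q):=\omega_0(r\lambda)^\vartheta+\omega_2(r)\le2,\qquad
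 \vartheta:=\frac\sigma{2(p_++1)} .
\]

\begin{lem}\label{freeze}
Let $Q$ be admissible.
\begin{itemize}
\item[\rm(a)] If $A\ge1$, $w\in u+W^{1,1}_0(Q';\R^N)$ and
$\fint_{Q'}\jp{Dw}^{q+\sigma}\le(A\lambda)^{q+\sigma}$, then
\[
 \fint_{Q'}F_0(Du)\,dx\le\fint_{Q'}F_0(Dw)\,dx+CA^{p_++2}\kappa\lambda^q .
\]
\item[\rm(b)] If $\D$ is a partition of $Q'$ into congruent cubes, then
\[
 \avg_{P\in\D}|E(P)-E_q(P)|\le C\kappa\lambda^q .
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) Put $g=\jp{Dw}/\lambda$. By \eqref{log} and $d\le\sigma/4$,
\begin{equation}\label{fr1}
 \jp{Dw}^{q+d}\le C\lambda^q(1+g)^{q+\sigma/4},\qquad
 \log(e\jp{Dw})\le C\log(1/r)\,(1+g)^{\sigma/4}.
\end{equation}
Hence (F3) gives
\[
 |F(x,w,Dw)-F_0(Dw)|\le C\lambda^q
 \big[\omega_0(\sqrt n\,r+|w-(u)_{Q'}|)+\omega_2(r)\big](1+g)^{q+\sigma/2}.
\]
Poincar\'e's inequality, applied to $w-u$ and to $u$, shows that
$\fint_{Q'}|w-(u)_{Q'}|\le CAr\lambda$. We use H\"older's inequality with the
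exponents $2(q+\sigma)/\sigma$ and $(q+\sigma)/(q+\sigma/2)$, then
$\omega_0\le1$, and then the concavity of $\omega_0$. The result is
\[
 \fint_{Q'}|F(x,w,Dw)-F_0(Dw)|\,dx\le CA^{p_++2}\kappa\lambda^q .
\]
By \eqref{RH} this also applies to $w=u$, with $A=C$. The two estimates and the
minimality of $u$ give (a).

(b) The function $h(t)=d\,t^{q+d}\log t$ is nondecreasing and convex on
$[1,\infty)$, and $|t^{p(x_P)}-t^q|\le h(t)$ there. By Jensen's inequality,
$|E(P)-E_q(P)|\le2\fint_Ph(\jp{Du})$. Finally, \eqref{fr1} with $w=u$ and
\eqref{RH} give $\fint_{Q'}h(\jp{Du})\le C\omega_2(r)\lambda^q$.
\end{proof}

We now prove Evans' Caccioppoli inequality \cite{E}, with a remainder. It is
essential that its constant does not depend on the size of $z$.

\begin{lem}\label{cacc}
Let $Q$ be admissible and $|z|\le2^{n+1}\lambda$. Put $\psi=\psi_{q,\jp z}$ and
$v(x)=u(x)-(u)_{Q'}-z(x-x_0)$. Then
\[
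 \fint_{\frac14Q}\psi(|Dv|)\,dx
 \le C\fint_{Q'}\psi\Big(\frac{|v|}r\Big)dx+C\kappa\lambda^q .
\]
\end{lem}

\begin{proof}
Let $G(\xi)=F_0(z+\xi)-F_0(z)-DF_0(z)\cdot\xi$. By (F1) and \eqref{int},
\begin{equation}\label{G}
 |G(\xi)|\le C\psi(|\xi|),\qquad|DG(\xi)|\le C(\jp z+|\xi|)^{q-2}|\xi| .
\end{equation}
Take $r/4\le\rho_1<\rho_2\le r/2$ and a cut-off function $\eta$ as in the proof
of Proposition \ref{high}. Put $T=Q_{\rho_2}\setminus Q_{\rho_1}$ and
$A_0=r/(\rho_2-\rho_1)$. By density, (F2) applies to $\eta v$. Therefore
\[
 \frac1L\int_{Q_{\rho_1}}\psi(|Dv|)\le\int_{Q_{\rho_2}}G(D(\eta v))
 \le\int_{Q_{\rho_2}}G(Dv)+C\int_T\big[\psi(|Dv|)+\psi(|D(\eta v)|)\big].
\]
By \eqref{RH} and Poincar\'e's inequality, $w=u-\eta v$ satisfies the assumption
of Lemma \ref{freeze}(a) with $A=CA_0$. Since $Dw=z+D((1-\eta)v)$ and
$\int D(\eta v)=0$, we obtain
\[
 \int_{Q_{\rho_2}}G(Dv)\le\int_TG\big(D((1-\eta)v)\big)
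 +CA_0^{p_++2}\kappa\lambda^qr^n .
\]
Combining these inequalities with \eqref{G}, we have
\[
 \int_{Q_{\rho_1}}\psi(|Dv|)\le C\int_T\psi(|Dv|)
 +CA_0^{p_++2}\Big(\int_{Q'}\psi\Big(\frac{|v|}r\Big)+\kappa\lambda^qr^n\Big).
\]
Hole filling and \cite[Lemma 6.1]{G} complete the proof.
\end{proof}

The rest of this section gives a criterion for regular points. It is of the type
found in \cite{FM}, and the proof is a blow-up argument as in \cite{EG,CFM}. We
include it because we need a form that is not in those papers. For an admissible
cube $Q$ put $a=\jp{(Du)_Q}$ and
\[
 \Theta(Q):=\frac1a\fint_Q|Du-(Du)_Q|\,dx,\qquad
 \Phi(Q):=\fint_Q\psi_{q,1}\Big(\frac{|Du-(Du)_Q|}a\Big)dx .
\]
By \eqref{B}, \eqref{id} and Jensen's inequality,
\begin{equation}\label{rel}
 a\le\lambda\le a(1+\Theta),\qquad\psi_{q,1}(\Theta)\le\Phi,\qquad
 E(Q)\approx a^q\Phi .
\end{equation}
In particular $\Theta\le C\Phi^{1/2}$ if $\Phi\le1$. Since
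$\psi_{q,1}(\Theta)=(1+\Theta)^q(\Theta/(1+\Theta))^2$, we also have, for
$\ep\in(0,1)$,
\begin{equation}\label{bad}
 \Theta(Q)>\ep\quad\Longrightarrow\quad\lambda(Q)^q\le C\ep^{-2}E(Q).
\end{equation}

\begin{lem}\label{decay}
There is $c_0$, depending only on the data, with the following property. Let
$\tau\in(0,1/8]$ and $M\in[1,\infty]$, where $M=\infty$ is allowed only if
\textup{(F4)} holds uniformly. Then there is $\ep_0>0$ such that, for every
admissible $Q$ with $\jp{(Du)_Q}\le M$ and $\Phi(Q)+\kappa(Q)^{1/2}\le\ep_0$,
\[
 \Phi(\tau Q)\le c_0\tau^2\big(\Phi(Q)+\kappa(Q)^{1/2}\big).
\]
\end{lem}

\begin{proof}
Suppose that the conclusion fails for cubes $Q^k=Q_{r_k}(x_k)$ with
\[
 0<t_k^2:=\Phi(Q^k)+\kappa(Q^k)^{1/2}\to0 .
\]
Put $q_k=p(x_k)$, $z_k=(Du)_{Q^k}$ and $a_k=\jp{z_k}\le M$. On the unit cube
$Q_1=Q_1(0)$ define
\[
 w_k(y)=\frac{u(x_k+r_ky)-(u)_{Q^k}-r_kz_ky}{r_ka_kt_k},
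\]
and let $\Psi_k(t)=t_k^{-2}\psi_{q_k,1}(t_kt)=(1+t_kt)^{q_k-2}t^2$. Then
$\int_{Q_1}\Psi_k(|Dw_k|)\le1$, and $\Psi_k(t)\ge t^{p_*}/2$ for $t\ge1$. Along a
subsequence, $w_k\rightharpoonup w$ in $W^{1,p_*}(Q_1)$, with
$\|Dw\|_{L^{p_*}}\le C$. Also, for fixed $\rho\in(0,1]$,
\begin{equation}\label{ratio}
 \lambda(\rho Q^k)/a_k\to1,\qquad\jp{(Du)_{\rho Q^k}}/a_k\to1 .
\end{equation}

Let $F_0$ be the integrand frozen on $Q^k$, and let $G$ be as in the proof of
Lemma \ref{cacc}, with $z=z_k$. Put
\[
 \A_k=a_k^{2-q_k}D^2F_0(z_k),\qquad
 G_k(\xi)=a_k^{-q_k}t_k^{-2}G(a_kt_k\xi).
\]
By (F1) and (F2) we may assume that $\A_k\to\A$, where $|\A|\le L$ and $\A$
satisfies the Legendre--Hadamard condition with constant $1/L$. We use (F4) if
$|\xi|\le t_k^{-1/2}$, and \eqref{G} otherwise. For large $k$ this gives
\begin{equation}\label{lin}
 |DG_k(\xi)-\A_k\xi|\le\mu_M(t_k^{1/2})|\xi|+Ct_k^{(p_*-1)/2}\Psi_k(|\xi|).
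\end{equation}
Let $\phi\in C_c^\infty(Q_{1/2};\R^N)$. Apply Lemma \ref{freeze}(a) to the map
$u+r_ka_kt_k\phi((x-x_k)/r_k)$, for which $A=C$ when $k$ is large. Since
$\kappa(Q^k)\le t_k^4$, we get
\[
 \int_0^1\!\!\int_{Q_{1/2}}DG_k(Dw_k+tD\phi)\cdot D\phi\,dy\,dt\ge-Ct_k^2 .
\]
By \eqref{lin}, the limit inequality is
$\int\A Dw\cdot D\phi+\frac12\int\A D\phi\cdot D\phi\ge0$. Replacing $\phi$ by
small multiples of $\pm\phi$, we find $\operatorname{div}(\A Dw)=0$ in
$Q_{1/2}$. By the interior estimates for elliptic systems with constant
coefficients (see \cite{CFM}), $w$ is smooth there and
\begin{equation}\label{harm}
 \sup_{Q_{1/4}}\big(|Dw|+|D^2w|\big)\le C .
\end{equation}

Apply Lemma \ref{poinc} on $Q_{2\tau}$ to $w_k-w$, with $\psi=\Psi_k$. The means
of $Dw_k-Dw$ over fixed cubes tend to zero. Letting first $k\to\infty$ and then
$m\to\infty$, we obtain
\begin{equation}\label{strong}
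 \fint_{Q_{2\tau}}\Psi_k\Big(\frac{|w_k-w-(w_k-w)_{Q_{2\tau}}|}{2\tau}\Big)dy\to0 .
\end{equation}
Now use Lemma \ref{cacc} on the cube $4\tau Q^k$, with $z=z_k+a_kt_kDw(0)$. For
large $k$, \eqref{ratio} shows that this $z$ is allowed, that
$\kappa(4\tau Q^k)\le\kappa(Q^k)\le t_k^4$, and that both $\jp z$ and
$\jp{(Du)_{\tau Q^k}}$ lie in $[a_k/2,2a_k]$. Hence, by Jensen's inequality,
\begin{align*}
 \frac{\Phi(\tau Q^k)}{t_k^2}
 &\le C\fint_{Q_\tau}\Psi_k(|Dw_k-Dw(0)|)\,dy\\
 &\le C\fint_{Q_{2\tau}}
 \Psi_k\Big(\frac{|w_k-(w_k)_{Q_{2\tau}}-Dw(0)y|}{4\tau}\Big)dy+Ct_k^2 .
\end{align*}
By \eqref{harm} and \eqref{strong}, the upper limit of the right hand side is at
most $C\tau^2$. This is a contradiction if $c_0>C$.
\end{proof}

For $b\in(0,1)$ put $\kappa_b(r):=\omega_0(4r^{1-b})^\vartheta+\omega_2(r)$. This
tends to zero with $r$, and
\begin{equation}\label{kb}
 \lambda(Q)\le4r^{-b}\quad\Longrightarrow\quad\kappa(Q)\le\kappa_b(r).
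\end{equation}

\begin{prop}\label{crit}
Let $b\in(0,1)$. Suppose either that $M=\infty$ and \textup{(F4)} holds
uniformly, or that $1\le M<\infty$ and \eqref{H} holds. There are
$\ep\in(0,1)$ and $\bar r>0$ such that, if $Q$ is admissible with side
$r\le\bar r$ and
\[
 \Theta(Q)\le\ep,\qquad\lambda(Q)\le\min\{M,r^{-b}\},
\]
then $Q'\cap\Sigma_0=\emptyset$. If \eqref{H} holds, then also
$Q'\cap\Sigma_1=\emptyset$.
\end{prop}

\begin{proof}
Fix $\tau\le1/8$ with $c_0\tau\le1$, and let $\ep_0$ be given by Lemma
\ref{decay} for $\tau$ and $4M$. We choose a small $\ep_1\le\ep_0/2$ below, and
after it $\ep$ and $\bar r$. For $y\in Q'$ put
\[
 \rho_j=\tau^jr/4,\qquad P_j=Q_{\rho_j}(y),\qquad
 a_j=\jp{(Du)_{P_j}},\qquad\Phi_j=\Phi(P_j).
\]
We claim that, for all $j\ge0$,
\begin{equation}\label{ind}
 \Phi_j\le\ep_1,\qquad a_j\le2\rho_j^{-b},\qquad a_j\le4M .
\end{equation}

Let $a=\jp{(Du)_Q}$. If $\ep\le4^{-n}/2$, then $a/2\le a_0\le2a$. The function
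$g=|Du-(Du)_{P_0}|/a_0$ satisfies $\fint_{P_0}g\le C\ep$. By \eqref{RH} on
$Q_{r/2}(y)\subset Q$, it also satisfies $\fint_{P_0}g^{p(y)+\sigma}\le C$.
Separating the sets $\{g\le T\}$ and $\{g>T\}$, we get
$\Phi_0\le C(T^{p_+}\ep+T^{-\sigma})$ for all $T\ge1$. So \eqref{ind} holds for
$j=0$ if $\ep$ is small.

Suppose that \eqref{ind} holds up to the index $j$. If $\ep_1$ is small, then
$\lambda(P_j)\le2a_j$ by \eqref{rel}, and so $\kappa(P_j)\le\kappa_b(\rho_j)$.
Take $\bar r$ such that $\kappa_b(\bar r)^{1/2}\le\ep_1$. Lemma \ref{decay} and
\eqref{rel} give
\begin{equation}\label{rec}
 \Phi_{j+1}\le\tau\big(\Phi_j+\kappa_b(\rho_j)^{1/2}\big),\qquad
 a_{j+1}\le\big(1+C\tau^{-n}\Phi_j^{1/2}\big)a_j .
\end{equation}
The first two inequalities in \eqref{ind} follow for $j+1$, provided that
$1+C\tau^{-n}\ep_1^{1/2}\le\tau^{-b}$. The third is trivial if $M=\infty$.
Under \eqref{H} we have $\kappa_b(\rho)^{1/2}\le C_*\rho^\beta$ for some
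$\beta\in(0,1/2]$, and \eqref{rec} implies
\begin{equation}\label{geo}
 \Phi_i\le(\ep_1+C_*\bar r^\beta)\tau^{i\beta}\qquad\text{for }i\le j+1 .
\end{equation}
For small $\ep_1$ and $\bar r$ the product of the factors in \eqref{rec} is then
at most $2$, whence $a_{j+1}\le2a_0\le4M$. This proves the claim.

By \eqref{rec}, $\Phi_j\to0$ uniformly in $y\in Q'$. Using \eqref{rec} again, for
every $\gamma<1$ we have $\lambda(P_j)\le2a_j\le c\rho_j^{\gamma-1}$, with $c$
independent of $j$ and $y$. Morrey's theorem gives
$u\in C^{0,\gamma}_\loc(Q')$. Under \eqref{H} we have $a_j\le2a_0$, and
\eqref{geo} gives $\fint_{P_j}|Du-(Du)_{P_j}|\le c\rho_j^{\beta/2}$. By
Campanato's theorem, $Du$ is locally H\"older continuous in $Q'$.
\end{proof}

\section{Proof of the main theorems}

The proof has four parts. Part 1 establishes a recursive inequality for the
integrated excess. Parts 2 and 3 deduce Theorems \ref{T1} and \ref{T2} from it.
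Part 4 improves the inequality in the convex case and proves Theorem \ref{T3}.
We write $\Sigma=\Sigma_1$ when \eqref{H} is assumed, and $\Sigma=\Sigma_0$
otherwise. Since $\Sigma_0\subset\Sigma_1$ and $\Omega'$ is arbitrary, it is
enough to study $\Sigma$ inside $\Omega'$.

\medskip\noindent{\bf Part 1.}
Let $Q$ be admissible, and let $m=2^l$ with $l\ge2$. Let $\D$ be the partition of
$Q'$ into $m^n$ congruent cubes. The cube $\frac14Q$ is the union, up to a null
set, of a subfamily $\D^\circ\subset\D$. Take $z=(Du)_{Q'}$, so that
$|z|\le2^n\lambda$, and let $v$ and $\psi$ be as in Lemma \ref{cacc}. Note that
$(v)_{Q'}=0$.

By \eqref{B} and \eqref{id},
\[
 \avg_{P\in\D^\circ}E_q(P)\le C\fint_{\frac14Q}\psi(|Dv|)\,dx,\qquad
 \fint_{Q'}\psi(|Dv|)\,dx\le CE_q(Q').
\]
Averaging \eqref{id} over $P\in\D$, we also get
\[
 \avg_{P\in\D}\psi(|(Dv)_P|)\le C\avg_{P\in\D}B_q(z,(Du)_P-z)
 =C\Big[E_q(Q')-\avg_{P\in\D}E_q(P)\Big].
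\]
We insert these three estimates into Lemmas \ref{cacc} and \ref{poinc}. With a
constant $c_1$ that depends only on the data, and not on $m$, we obtain
\[
 \avg_{P\in\D^\circ}E_q(P)\le\frac{c_1}mE_q(Q')
 +c_1\Big[E_q(Q')-\avg_{P\in\D}E_q(P)\Big]+C\kappa\lambda^q .
\]
In Parts 1--3 we fix $m\ge2c_1$, depending only on the data. We move the negative
term to the left and change the exponents by Lemma \ref{freeze}(b). Since
$E_q(Q')=E(Q')$, the result is
\begin{equation}\label{key}
 \avg_{P\in\D^\circ}E(P)+c_1\avg_{P\in\D}E(P)
 \le\big(c_1+\tfrac12\big)E(Q')+C\kappa\lambda^q .
\end{equation}

Now let $K\subset\Omega'$ be any compact set. For $r$ so small that all the cubes
involved are admissible, define
\[
 K_r:=\{x:Q_r(x)\cap K\ne\emptyset\},\qquad S(r):=\int_{K_r}E(Q_r(x))\,dx,
\]
\[
 R(r):=\int_{K_{r/2}}\kappa(Q_r(x))\,\lambda(Q_r(x))^{p(x)}dx .
\]
These integrals are finite, because $H\in L^{1+2\sigma}(\Omega')$. For
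$Q=Q_r(x)$ the cubes of $\D$ have the form $Q_{r/2m}(x+y)$, where $y$ runs
through a finite set that does not depend on $x$. If one of these cubes meets
$K$, then so does $Q_{r/2}(x)$. Hence $K_{r/2m}-y\subset K_{r/2}$. Since
$E\ge0$, it follows that
\begin{equation}\label{shift}
 \int_{K_{r/2}}E(Q_{r/2m}(x+y))\,dx\ge S\Big(\frac r{2m}\Big)
 \qquad\text{for each such }y .
\end{equation}
Integrating \eqref{key} over $x\in K_{r/2}$, we conclude that
\begin{equation}\label{main}
 S\Big(\frac r{2m}\Big)\le\theta\,S\Big(\frac r2\Big)+CR(r),\qquad
 \theta:=\frac{c_1+1/2}{c_1+1}<1 .
\end{equation}

We shall use the following consequence. Suppose that
\begin{equation}\label{Rhyp}
 R(r)\le e(r)S(r)+C_*r^\beta,\qquad\text{where }\beta>0
 \text{ and }\lim_{r\to0}e(r)=0 .
\end{equation}
Choose $\delta\in(0,\beta]$ with $\theta m^\delta<1$. Then
\begin{equation}\label{Sdec}
 S(2^{-k})\le C_*2^{-\delta k}\qquad\text{for all large }k .
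\end{equation}
Indeed, by \eqref{main} the numbers $s_k=2^{\delta k}S(2^{-k})$ satisfy
\[
 s_{k+l+1}\le\theta m^\delta s_{k+1}+C(2m)^\delta e(2^{-k})\,s_k+C_* .
\]
For large $k$ the two coefficients on the right add up to at most
$(1+\theta m^\delta)/2<1$. So $(s_k)$ is bounded, by induction.

Finally, the cubes on which $Du$ is large contribute little. By \eqref{fub},
\begin{equation}\label{large}
 \int_{\{x\in K_{r/2}\,:\,\lambda(Q_r(x))>r^{-1/2}\}}
 \lambda(Q_r(x))^{p(x)}dx\le C_*r^{\sigma/2}.
\end{equation}

\medskip\noindent{\bf Part 2.} \emph{Proof of Theorem \ref{T1}.}
Let $K\subset\Omega'$ be an arbitrary compact set. By \eqref{H} we have
$\kappa_{1/2}(r)\le C_*r^\beta$, with $\beta=\alpha\vartheta/2\le\sigma/2$. So
\eqref{kb}, \eqref{fub} and \eqref{large} give $R(r)\le C_*r^\beta$. Thus
\eqref{Sdec} holds, with $\delta$ depending only on the data and $\alpha$. Put
$s=\delta/4$ and
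\[
 O(x,r):=\fint_{Q_r(x)}|Du-(Du)_{Q_r(x)}|\,dy .
\]
Considering the cases $\Theta\ge1$ and $\Theta<1$ in \eqref{rel}, we find
$O\le C(E+\lambda^{1/2}E^{1/2})$ for the cube $Q_r(x)$. By the Cauchy--Schwarz
inequality, \eqref{fub} and \eqref{Sdec},
\begin{equation}\label{O}
 \int_KO(x,r)\,dx\le C_*r^{2s}\qquad\text{for small dyadic }r .
\end{equation}

Let $U\Subset\Omega'$ be open, and take for $K$ a compact neighbourhood of
$\overline U$. If $x,y\in U$ and $|x-y|<r/2$, the centres of the cubes of side
$r$ containing both points fill a set of measure at least $(r/2)^n$. This set
lies in $K$ when $r$ is small. Hence \eqref{O} gives
\[
 \iint_{\{x,y\in U,\ |x-y|<r/2\}}|Du(x)-Du(y)|\,dx\,dy\le C_*r^{n+2s}.
\]
Multiplying by $r^{-n-s}$ and summing over dyadic $r$, we get
$Du\in W^{s,1}(U)$. If $p$ is constant, then
$\fint_Q|V_p(Du)-V_p((Du)_Q)|^2\le CE(Q)$ by \eqref{B} and \eqref{id}. The same
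argument, with \eqref{Sdec} in place of \eqref{O}, gives
$V_p(Du)\in W^{s,2}(U)$.

The dimension estimate now follows by a covering argument, as in \cite{M1}. For
$r=2^{-k}$ let $A_k=\{x\in U:O(x,r)>r^s\}$. If $x\in A_k$ and $y\in Q_r(x)$, then
$Q_r(x)\subset Q_{2r}(y)$, so $O(y,2r)\ge2^{-n-1}r^s$. By \eqref{O}, the union of
the cubes $Q_r(x)$ with $x\in A_k$ has measure at most $C_*r^s$. So $A_k$ can be
covered by $C_*r^{s-n}$ cubes of side $2r$. It follows that
$A=\bigcap_j\bigcup_{k\ge j}A_k$ has Hausdorff dimension at most $n-s$.

If $x\in U\setminus A$, then $\sum_kO(x,2^{-k})<\infty$. Hence the means of $Du$
over $Q_{2^{-k}}(x)$ converge, $\lambda(Q_{2^{-k}}(x))$ is bounded by some finite
$M$, and $\Theta(Q_{2^{-k}}(x))\to0$. Proposition \ref{crit}, with this $M$ and
$b=1/2$, shows that $x\notin\Sigma_1$. Thus $\Sigma_1\cap U\subset A$. \qed

\medskip\noindent{\bf Part 3.} \emph{Proof of Theorem \ref{T2}.}
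Let $K\subset\Sigma\cap\Omega'$ be compact, and let $\ep$ and $\bar r$ be given
by Proposition \ref{crit} for $M=\infty$ and $b=1/2$. Let $r\le\bar r$ be small,
$x\in K_{r/2}$ and $Q=Q_r(x)$. Then $Q'$ meets $\Sigma$. So either
$\lambda(Q)>r^{-1/2}$, or else $\lambda(Q)\le r^{-1/2}$ and $\Theta(Q)>\ep$. In
the second case, \eqref{bad} and \eqref{kb} give
\[
 1\le\lambda(Q)^{p(x)}\le C_*E(Q),\qquad\kappa(Q)\le\kappa_{1/2}(r).
\]
The first case is covered by \eqref{large}. Since $K_{r/2}\subset K_r$, we obtain
\[
 R(r)\le C_*\kappa_{1/2}(r)S(r)+C_*r^{\sigma/2},\qquad
 |K_{r/2}|\le C_*S(r)+C_*r^{\sigma/2}.
\]
The first inequality is \eqref{Rhyp} with $\beta=\sigma/2$. So \eqref{Sdec}
holds, with $\delta\le\sigma/2$ depending only on the data. The second inequality
then gives $|K_{r/2}|\le C_*r^\delta$ for small dyadic $r$, and hence for all
small $r$. This is the assertion. \qed

\medskip\noindent{\bf Part 4.} \emph{Proof of Theorem \ref{T3}.}
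Here we compare $u$ with the minimizer of the frozen functional, as in \cite{RT}.
Let $Q$ be admissible, and let $w$ minimize $\int_{Q'}F_0(Dw)$ in
$u+W^{1,q}_0(Q';\R^N)$. We use two classical estimates, whose constants are
uniform for $q\in[p_-,p_+]$. The first is higher integrability up to the
boundary \cite[Theorem 6.8]{G}. After decreasing $\sigma$, depending only on the
data, and $r_0$ with it, this reads
\[
 \fint_{Q'}\jp{Dw}^{q+\sigma}dx\le C\fint_{Q'}\jp{Du}^{q+\sigma}dx
 \le C\lambda^{q+\sigma}.
\]
The second follows from \eqref{convex} and (F1) by difference quotients; see
\cite[Chapter 8]{G} and \cite{DE}. It states that
$V_q(Dw)\in W^{1,2}_\loc(Q')$ and
\begin{equation}\label{W22}
 \fint_{\frac14Q}|D(V_q(Dw))|^2dx\le\frac C{r^2}\fint_{Q'}\jp{Dw}^qdx
 \le\frac{C\lambda^q}{r^2}.
\end{equation}
By the first estimate, Lemma \ref{freeze}(a) applies to $w$ with $A=C$. The
Euler--Lagrange system of $w$, together with \eqref{convex}, \eqref{int} and
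\eqref{B}, therefore gives
\begin{equation}\label{comp}
 \fint_{Q'}|V_q(Du)-V_q(Dw)|^2dx\le C\fint_{Q'}\big[F_0(Du)-F_0(Dw)\big]dx
 \le C\kappa\lambda^q .
\end{equation}

Let $m=2^l\ge4$ now be arbitrary. Since $V_q$ maps $\R^{N\times n}$ onto itself,
\eqref{id} and \eqref{B} show that
\[
 E_q(P)\le C\fint_P\big|V_q(Du)-(V_q(Dw))_P\big|^2dx
 \qquad\text{for }P\in\D^\circ .
\]
We use Poincar\'e's inequality for $V_q(Dw)$ in each $P$, and then \eqref{W22},
\eqref{comp} and Lemma \ref{freeze}(b). This gives
\begin{equation}\label{key2}
 \avg_{P\in\D^\circ}E(P)\le C(m^{-2}+\kappa)\lambda^q,
\end{equation}
with $C$ independent of $m$.

Fix $b\in(0,1)$, and let
\[
 Z=\Big\{x\in\Omega':\limsup_{r\to0}r^b\lambda(Q_r(x))>0\Big\}.
\]
Since $\lambda^{p_-}\le\fint H$ and $H\in L^1(\Omega')$, the standard density
theorem for Hausdorff measures \cite[Chapter 2]{G} gives
$\dim_{\mathcal H}Z\le\max\{n-bp_-,0\}$. The function
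$x\mapsto\lambda(Q_r(x))$ is continuous. Therefore
$(\Sigma\cap\Omega')\setminus Z$ is covered by countably many compact sets
$K\subset\Sigma\cap\Omega'$, for each of which there is $r_K>0$ such that
\[
 \lambda(Q_r(x))\le2^{-n}r^{-b}\qquad\text{for all }x\in K,\ r\le r_K .
\]

Fix such a set $K$. Let $r$ be small, $x\in K_{r/2}$ and $Q=Q_r(x)$. Then
$Q\subset Q_{2r}(x')$ for some $x'\in K$, so $\lambda(Q)\le r^{-b}$. Since $Q'$
meets $\Sigma$, Proposition \ref{crit} with $M=\infty$ gives $\Theta(Q)>\ep$. By
\eqref{bad} and \eqref{kb}, we have $1\le\lambda(Q)^{p(x)}\le C_*E(Q)$ and
$\kappa(Q)\le\kappa_b(r)$. Integrating \eqref{key2} over $K_{r/2}$ and using
\eqref{shift}, we obtain
\[
 S\Big(\frac r{2m}\Big)\le c_2\big(m^{-2}+\kappa_b(r)\big)S(r),\qquad
 |K_{r/2}|\le c_2S(r),
\]
where $c_2$ depends neither on $m$ nor on $r$.

Given $\delta<2$, choose $m$ so large that $2c_2m^{-2}\le(2m)^{-\delta}$. For all
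$r$ so small that $\kappa_b(r)\le m^{-2}$ we then have
$S(r/2m)\le(2m)^{-\delta}S(r)$. Hence $|K_{r/2}|\le C_*r^\delta$ along a
geometric sequence of radii, and $\dim_{\mathcal H}K\le n-\delta$. Letting
$\delta\to2$, we get $\dim_{\mathcal H}K\le n-2$. Consequently
\[
 \dim_{\mathcal H}(\Sigma\cap\Omega')\le\max\{n-2,\,n-bp_-\},
\]
and the theorem follows as $b\to1$. \qed

\end{document}
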